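\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\EE{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cP{\mathcal{P}}
\newcommand\cT{\mathcal{T}}
\newcommand\cW{\mathcal{W}}
\newcommand\eps{\varepsilon}
\newcommand\s{\sigma}
\newcommand\ii{\mathrm{i}}
\newcommand\HS{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

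\title{The limiting spectral law of the non-Hermitian SYK model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the Sachdev--Ye--Kitaev Hamiltonian on $N$ Majorana fermions, with interactions of even order $q\le N/2$ and complex Gaussian couplings. We show that if $q^2/N\to\lambda\in(0,\infty]$ then the distribution of the eigenvalues of $X$ converges to the Brown measure of the $e^{-2\lambda}$-deformed circular operator. In particular the circular law holds whenever $q\gg\sqrt N$. We also obtain the corresponding elliptic laws.

The matrix $X$ has dimension $n=2^{N/2}$, but for $q=o(N)$ it depends on only $n^{o(1)}$ random variables. The main step of the proof is deterministic: we use a small fraction of the rows and columns to simulate, within the model, perturbations of arbitrarily high order, and these remove the smallest singular values.
\end{abstract}

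\maketitle

\section{Introduction}

The \emph{spectral distribution} of an $n\times n$ matrix $M$ with eigenvalues $\zeta_1,\dots,\zeta_n$ is the measure
\[\mu_M=n^{-1}\sum_j\delta_{\zeta_j}.\]
For non-Hermitian random matrices the basic limit theorem is the circular law, which Tao and Vu \cite{TV} established for all iid matrices of finite variance. Limit laws are now known for sparse matrices \cite{RT,SSS}, random regular digraphs \cite{HH}, matrices with a variance profile \cite{HS} or with decaying correlations \cite{AK}, and polynomials in GUE matrices \cite{CKMYZ}. In all of these models each row carries some randomness of its own.

The random matrices of many-body physics are of a different kind, since their dimension far exceeds their number of parameters. The standard example is the Sachdev--Ye--Kitaev (SYK) model. Let $N$ be even, put $n=2^{N/2}$, and let $\psi_1,\dots,\psi_N$ be \emph{Majorana matrices}: Hermitian $n\times n$ matrices with $\psi_i\psi_j+\psi_j\psi_i=2\delta_{ij}$. For $S=\{s_1<\dots<s_k\}\subseteq[N]$ let $\Psi_S=\ii^{\lfloor k/2\rfloor}\psi_{s_1}\cdots\psi_{s_k}$, which is Hermitian and unitary. The SYK Hamiltonian of order $q$ is
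\begin{equation}\label{eq:H}
H=\binom Nq^{-1/2}\sum_{|S|=q}g_S\Psi_S,
\end{equation}
where the $g_S$ are independent standard real Gaussians.

Feng, Tian and Wei \cite{FTW}, following work of Erd\H{o}s and Schr\"oder \cite{ES} on quantum spin glasses, showed that $\mu_H$ tends to a Gaussian if $q\ll\sqrt N$ and to the semicircle law if $q\gg\sqrt N$. In the \emph{double-scaling} regime $q\asymp\sqrt N$ it tends to a law interpolating between the two. (See \cite{BKM,BC,He} for recent finer results.) The joint limit of independent copies is described by the $Q$-Gaussian operators of Bo\.zejko and Speicher \cite{BS}. For $Q\in[0,1)$, a \emph{$Q$-Gaussian pair} consists of bounded self-adjoint operators $s_1,s_2$ in a von Neumann algebra with trace $\tau$ such that
\[\tau(s_{e_1}\cdots s_{e_k})=\sum_\pi Q^{\mathrm{cr}(\pi)}.\]
Here $\pi$ runs over the pairings of $[k]$ that only match positions $i,j$ with $e_i=e_j$, and $\mathrm{cr}(\pi)$ is the number of crossings.

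\begin{theorem}[{Pluma and Speicher \cite[Theorem 3.1]{PS}}]\label{thm:PS}
Let $q=q_N\le N/2$ be even with $q^2/N\to\lambda\in(0,\infty]$. Let $H_1,H_2$ be independent copies of $H$ and let $s_1,s_2$ be an $e^{-2\lambda}$-Gaussian pair. Then for all $e_1,\dots,e_k\in\{1,2\}$,
\[n^{-1}\EE\Tr(H_{e_1}\cdots H_{e_k})\to\tau(s_{e_1}\cdots s_{e_k}).\]
\end{theorem}

The \emph{non-Hermitian} SYK model is obtained by making the couplings complex. For fixed $\rho\in[0,1)$ put
\[X=\sqrt{\tfrac{1+\rho}2}\,H_1+\ii\sqrt{\tfrac{1-\rho}2}\,H_2\qquad\text{and}\qquad \mathsf{x}=\sqrt{\tfrac{1+\rho}2}\,s_1+\ii\sqrt{\tfrac{1-\rho}2}\,s_2 .\]
The case $\rho=0$ was proposed by Garc\'ia-Garc\'ia, S\'a and Verbaarschot \cite{GSV} as a basic model of non-Hermitian many-body quantum chaos, and its spectral density has been studied numerically \cite{GSV,GSV2}.

Theorem~\ref{thm:PS} provides a candidate for the limit of $\mu_X$, namely the \emph{Brown measure} $\mu_{\mathsf x}$ \cite{Brown}. This is the unique compactly supported probability measure on $\C$ with
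\[\int\log|z-\zeta|\,d\mu_{\mathsf x}(\zeta)=\tau(\log|\mathsf x-z|)\qquad\text{for all }z\in\C.\]
However, convergence of moments does not determine the eigenvalues of non-normal matrices. \'Sniady \cite{Sn} showed that the Brown measure is recovered after adding a suitably small Ginibre matrix, but this brings in $n^2$ new random variables. In the double-scaling regime $X$ depends on only $\exp(O(\sqrt{\log n}\log\log n))$ of them. To our knowledge, no limit law for $\mu_X$ was known for any $\lambda>0$. Our main theorem gives one for every $\lambda>0$.

\begin{theorem}\label{thm:main}
Let $q=q_N\le N/2$ be even with $q^2/N\to\lambda\in(0,\infty]$, and let $\rho\in[0,1)$. Then $\mu_X$ converges weakly to $\mu_{\mathsf x}$, in probability.
\end{theorem}

When $\lambda=\infty$ the operators $s_1,s_2$ are free semicircular elements and $\mu_{\mathsf x}$ is known explicitly \cite[Section 5]{BL}. We therefore obtain the circular law on the whole range of even $q$ in which the Hermitian model obeys the semicircle law.

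\begin{corollary}\label{cor:circular}
Let $q=q_N\le N/2$ be even with $q/\sqrt N\to\infty$. Then $\mu_X$ converges in probability to the uniform measure on the ellipse with semi-axes $1+\rho$ and $1-\rho$. For $\rho=0$ this is the circular law.
\end{corollary}

We make no claim about odd $q$ or about $q=o(\sqrt N)$, and we do not have a closed formula for $\mu_{\mathsf x}$ when $\lambda<\infty$. The next section outlines the proof.

\section{Description of the argument}\label{sec:sketch}

Write $\s_1(M)\ge\s_2(M)\ge\cdots$ for the singular values of $M$, and $\nu(M,\eta)$ for the number of them that are less than $\eta$. For an $n\times n$ matrix put
\[F_\eta(M)=\frac1n\sum_{j=1}^n\log\max\{\s_j(M),\eta\}.\]
We must show that $f_N(z)=n^{-1}\log|\det(X-z)|$ converges to $f(z)=\tau(\log|\mathsf x-z|)$. Theorem~\ref{thm:PS} determines the limit of $F_\eta(X-z)$ for fixed $\eta>0$, and $f_N(z)\le F_\eta(X-z)$. So the problem is to bound the determinant from below.

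The usual way to do this is to show that a pair of near-kernel vectors $u,v$ is destroyed by fresh randomness. Here this can fail outright. If $u,v$ are basis vectors of $(\C^2)^{\otimes N/2}$ at Hamming distance greater than $q$, then $u^*Xv$ is identically zero. We treat two ranges of singular values separately. Put
\begin{equation}\label{eq:scales}
\eta_0=\exp(-(\log N)^{11})\qquad\text{and}\qquad\delta_0=\exp(-(\log N)^5).
\end{equation}

In Section~\ref{sec:wegner} we prove that
\begin{equation}\label{eq:sketch-wegner}
\EE\,\nu(X-z,\eta)\le n\exp\big(-c\sqrt{\log(1/\eta)}\big)
\end{equation}
for small $\eta\ge\eta_0$, together with a version for certain principal submatrices. Gaussian integration by parts shows that the left and right near-kernels are almost uncoupled by monomials of degree exactly $q$. We then use an expansion property of these monomials to show that such subspaces must be small.

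This controls $F_{\eta_0}$, but leaves up to $n^{1-o(1)}$ singular values, any one of which could be exponentially small in $n$. Let $L_q$ be the span of the $\Psi_S$ with $|S|=q$. By subharmonicity it is enough to find, for a typical $M=X-z$, a \emph{single} small $Y\in L_q$ with
\begin{equation}\label{eq:sketch-repair}
n^{-1}\log|\det(M+Y)|\ge F_{\eta_0}(M)-o(1).
\end{equation}
Here $Y$ may depend on $M$.

To find $Y$ we set aside at most $n/N^2$ rows and columns, start from the truncated product of the singular values of the remaining principal submatrix, and recover the missing singular values in steps by bringing back rows and columns. This scheme is due to Sah, Sahasrabudhe and Sawhney \cite{SSS}, in whose setting each new row is random and recovers one singular value. In ours the new rows and columns are designed. In Section~\ref{sec:simulate} we show that elements of $L_q$ can border the submatrix so that the Schur complement contains essentially any operator computed by a short circuit, whatever its degree. The devices behind this are Valiant's representation of branching programs by determinants \cite{Val} and the perturbation gadgets of Hamiltonian complexity \cite{KKR}.

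The simulated operator acts on a space of dimension $n/N^{O(1)}$, and in Section~\ref{sec:compress} we show that half of any small subspace can be mapped injectively into this space. In Section~\ref{sec:step} we deduce that one step removes a constant fraction of the small singular values. Iterating $O(N)$ times gives \eqref{eq:sketch-repair} in Section~\ref{sec:iterate}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:completion}. Some routine proofs are collected in Appendix~\ref{sec:appendix}.

\section{Some preliminaries}\label{sec:prelim}

We fix $\kappa\in(0,1)$ so that $\kappa\sqrt N\le q\le N/2$ and $1-\rho\ge2\kappa^2$. All constants may depend on $\kappa$, and $N$ is always sufficiently large. We put $d=\binom Nq$. We let $G$ denote the matrix \eqref{eq:H} with standard \emph{complex} Gaussian coefficients, so that $X$ has the law of $\sqrt\rho\,H+\sqrt{1-\rho}\,G$ with $H,G$ independent.

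We write $\tr$ for the normalized trace, $\|Y\|_2^2=\tr(Y^*Y)$ and $\|Y\|_{\HS}^2=\Tr(Y^*Y)$. The operator norm is $\|Y\|$.

The Majorana matrices are unique up to unitary equivalence. We take them to act on $\cH=(\C^2)^{\otimes N/2}$ by
\[\psi_{2j-1}=\mathsf Z^{\otimes(j-1)}\otimes\mathsf X\otimes I,\qquad\psi_{2j}=\mathsf Z^{\otimes(j-1)}\otimes\mathsf Y\otimes I,\]
where $\mathsf X,\mathsf Y,\mathsf Z$ are the Pauli matrices. Given $r\ge0$ we write $\cH=(\C^2)^{\otimes r}\otimes\cH'$ and view operators on $\cH$ as block matrices indexed by \emph{words} $x\in\{0,1\}^r$. For $\Omega\subseteq\{0,1\}^r$ we let $\cH_\Omega=\C^\Omega\otimes\cH'$, and we let $M_\Omega$ be the corresponding principal submatrix of $M$.

We call $\Psi_S$ a \emph{monomial} of degree $|S|$, and $L_w$ is the span of the monomials of degree $w$. The monomials are an orthonormal basis for $\|\cdot\|_2$, and we write $\widehat Y(T)=\tr(\Psi_TY)$. Put $\Ad_SY=\Psi_SY\Psi_S$. Then
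\begin{equation}\label{eq:Ad}
\Ad_S\Ad_{S'}=\Ad_{S\triangle S'}\qquad\text{and}\qquad\Ad_S\Psi_T=(-1)^{|S||T|-|S\cap T|}\Psi_T.
\end{equation}

We shall twice use the following integration by parts formula.

\begin{lemma}\label{lem:stein}
Let $M=M_0+\sum_ig_iA_i$, where $M_0,A_i$ are fixed rectangular matrices and the $g_i$ are independent standard complex Gaussians. For $\eta>0$ put
\begin{equation}\label{eq:ab}
a=\eta^2(\eta^2+MM^*)^{-1}\qquad\text{and}\qquad b=\eta^2(\eta^2+M^*M)^{-1}.
\end{equation}
Then $\sum_i\EE\Tr(aA_ibA_i^*)=\EE\Tr\big((M-M_0)^*Mb\big)$.
\end{lemma}

Our other tool is a polynomial filter. Chebyshev polynomials are used in a similar way to prove expansion in \cite{CFM} and, for quantum states, in \cite{EH}. Let $I$ be a set of $\lfloor N/10\rfloor$ indices of Majorana matrices, and let $\Phi^I_w$ be the average of $\Ad_S$ over the $w$-element sets $S\subseteq I$. We say that $T$ is \emph{$t$-balanced in $I$} if $|I\cap T|\ge t$ and $|I\setminus T|\ge t$.

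\begin{lemma}\label{lem:filter}
Let $k\ge2$ be even, let $J\ge1$ be an integer and let $t>0$, with $kJ\le\sqrt N/4$ and $kt\le N/2$. There is a real linear combination $\cF=\sum_wc_w\Phi_w^I$, over even $w\le kJ$, with the following properties.
\begin{enumerate}
\item Each $\Psi_T$ is an eigenvector of $\cF$ with eigenvalue in $[-1,1]$. The eigenvalue is $1$ if $T=\emptyset$, and has modulus at most $2\exp(-\frac J2\sqrt{kt/N})$ if $T$ is $t$-balanced in $I$.
\item We have $\sum_w|c_w|\le5^J$. For each integer $j\ge1$ there is a set $\cW$ with $1\le|\cW|\le(J+1)j$ and $\sum_{w\notin\cW}|c_w|\le5^J/j!$.
\end{enumerate}
The coefficients $c_w$ and the set $\cW$ do not depend on the choice of $I$.
\end{lemma}

Both lemmas are proved in Appendix~\ref{sec:appendix}. Finally, the Chernoff bound for the hypergeometric distribution gives the following.

\begin{fact}\label{fact:balanced}
Let $I$ be a uniformly random $\lfloor N/10\rfloor$-subset of a ground set of size at most $N$. If $T$ and its complement each contain at least $t_0$ elements of the ground set, then $T$ is $(t_0/20)$-balanced in $I$ with probability at least $1-2e^{-t_0/200}$.
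\end{fact}

\section{Singular values at intermediate scales}\label{sec:wegner}

In this section we prove the following lemma. Its case $r=0$ is \eqref{eq:sketch-wegner}.

\begin{lemma}\label{lem:wegner}
There is a constant $K\ge1$ for which the following holds. Let $W=\alpha H+\beta G$ with $H,G$ independent, $0\le\alpha\le1$ and $\kappa\le\beta\le1$. Let $z\in\C$, $0\le r\le(\log N)^2$ and $\Omega\subseteq\{0,1\}^r$. If $\exp(-(\log N)^6)\le\delta\le1/2$ and $\eta=N^{-2r}\exp(-K\log^2(1/\delta))$, then
\[\EE\,\nu\big((W-z)_\Omega,\eta\big)\le\delta n.\]
\end{lemma}

Integration by parts only gives information about monomials of degree exactly $q$, while the filter involves many degrees. The next lemma lets us lower the degree, at the price of an error of small rank. Write $\dist_s(Y)$ for the $\|\cdot\|_2$-distance from $Y$ to the matrices of rank at most $s$.

\begin{lemma}\label{lem:rank}
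Let $0\le a,b\le1$ be $n\times n$ matrices and let $S_1,\dots,S_m\subseteq[N]$ be disjoint. Then
\[\dist_{\lceil n/m\rceil}(ab)^2\le\frac1m\sum_{i\ne j}\tr(a\Ad_{S_i\cup S_j}b).\]
\end{lemma}
\begin{proof}
The $m\times m$ block matrix with blocks $a\Psi_{S_i}\Psi_{S_j}b$ is a block column times a block row, so it has rank at most $n$. Its block diagonal is $I_m\otimes ab$, and for $i\ne j$ we have
\[\|a\Psi_{S_i}\Psi_{S_j}b\|_{\HS}^2=\Tr(a^2\Ad_{S_i\cup S_j}b^2)\le\Tr(a\Ad_{S_i\cup S_j}b).\]
By the Eckart--Young theorem,
\[m\sum_{l>\lceil n/m\rceil}\s_l(ab)^2\le\sum_{l>n}\s_l(I_m\otimes ab)^2\le\sum_{i\ne j}\Tr(a\Ad_{S_i\cup S_j}b).\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:wegner}]
Let $M=(W-z)_\Omega$. Define $a,b$ by \eqref{eq:ab} and extend them by zero to $\cH$. As $M$ is square, $\tr a=\tr b$. Let $\mu$ be their common expectation. Since $\nu(M,\eta)\le2\Tr b$, it suffices to derive a contradiction from $\mu\ge\delta/2$.

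Let $A=[2r]$. The projection onto $\cH_\Omega$ is a combination of even monomials in the $\psi_i$ with $i\in A$. For distinct $i,j\notin A$, conjugation by $\psi_i$ or by $\exp(\pi\psi_i\psi_j/4)$ fixes this projection and preserves the law of $W$. Hence it preserves the joint law of $(a,b)$. The second of these conjugations exchanges $\psi_i$ and $\psi_j$ up to sign. So the quantities $\EE\tr(a\Ad_Sb)$, $\Var\widehat a(S)$ and $\Var\widehat b(S)$ depend only on $S\cap A$ and $|S|$.

\smallskip
\emph{Step 1: monomials of degree $q$ do not couple $a$ and $b$.}
Apply Lemma~\ref{lem:stein} conditionally on $H$. Using $\|Mb\|\le\eta/2$ and $\EE\|G\|_2\le1$, we obtain
\[\frac{\beta^2}d\sum_{|S|=q}\EE\tr(a\Ad_Sb)\le\frac{\beta\eta}2.\]
Every term is non-negative. A uniformly random $q$-set has any prescribed intersection with $A$ with probability at least $N^{-2r}$. Therefore, for \emph{every} $S$ of size $q$,
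\begin{equation}\label{eq:gamma}
\EE\tr(a\Ad_Sb)\le\gamma:=\kappa^{-1}\exp(-K\log^2(1/\delta)).
\end{equation}

\smallskip
\emph{Step 2: averaging over $A$.}
Let $q_0=2\lfloor\kappa\sqrt N/4\rfloor$. Choose disjoint subsets $A',S_0,I_1,I_2,I_3$ of $[N]\setminus A$ with $|A'|=2r$, $|S_0|=q-2r-q_0$ and $|I_i|=\lfloor N/10\rfloor$. Fix a bijection $A\to A'$, write $T'$ for the image of $T\subseteq A$, and put
\[a^\circ=4^{-r}\sum_{T\subseteq A}\Ad_{T\cup(A'\setminus T')\cup S_0}a,\qquad b^\circ=4^{-r}\sum_{T\subseteq A}\Ad_{T\cup T'}b.\]
For all $T_1,T_2\subseteq A$, the symmetric difference of $T_1\cup(A'\setminus T_1')\cup S_0$ and $T_2\cup T_2'$ has size
\[|T_1\triangle T_2|+(2r-|T_1\triangle T_2|)+|S_0|=q-q_0.\]
So \eqref{eq:gamma} gives
\begin{equation}\label{eq:gamma2}
\EE\tr(a^\circ\Ad_Sb^\circ)\le\gamma\qquad\text{for all }S\subseteq I_1\cup I_2\cup I_3\text{ with }|S|=q_0.
\end{equation}
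The matrices $\EE a$ and $\EE b$ are combinations of even monomials, and they commute with every $\psi_i$, $i\notin A$. By \eqref{eq:Ad} they involve only monomials $\Psi_R$ with $R\subseteq A$. In both averages above the $T$-th term multiplies such a monomial by $(-1)^{|R\cap T|}$. Hence $\EE a^\circ=\EE b^\circ=\mu I$.

\smallskip
\emph{Step 3: the filtered matrices are nearly scalar.}
Put
\[t_0=\lfloor\kappa\sqrt N/10\rfloor,\qquad t=t_0/20,\qquad J=\lceil(1100/\kappa)^2\log^2(1/\delta)\rceil,\]
and let $k$ be the largest even integer with $kJ\le q_0/4$. As $J=O((\log N)^{12})$ we have $kJ\ge\kappa\sqrt N/9$. Let $\cF_1,\cF_2$ be the filters of Lemma~\ref{lem:filter} for $I_1,I_2$. Their eigenvalues on $t$-balanced sets have modulus at most $2\exp(-\kappa\sqrt J/100)\le\delta^{10}$. Put $Y_1=\cF_1a^\circ$ and $Y_2=\cF_2b^\circ$. By Step 2, and since $\sum_T\Var\widehat b(T)\le1$,
\begin{equation}\label{eq:unbalanced}
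\EE\|Y_2-\mu I\|_2^2\le\delta^{20}+\sum_{T\text{ not $t$-balanced in }I_2}\Var\widehat b(T).
\end{equation}

The map $W\mapsto b$ is $\eta^{-1}$-Lipschitz for $\|\cdot\|_2$, so the Gaussian Poincar\'e inequality gives $\Var\widehat b(T)\le2/(\eta^2d)$. At most $2\cdot4^rN^{t_0}$ sets $T$ contain, or omit, fewer than $t_0$ elements of $[N]\setminus A$. Since $d\ge N^{\kappa\sqrt N/3}$ and $\eta\ge\exp(-(\log N)^{13})$, these sets contribute at most $e^{-\sqrt N}$ to \eqref{eq:unbalanced}. By Fact~\ref{fact:balanced} and the symmetry of $\Var\widehat b(T)$, the other sets contribute at most $2e^{-t_0/200}$. The same reasoning applies to $a$. Thus $\EE\|Y_i-\mu I\|_2^2\le2\delta^{20}$ for $i=1,2$.

By Markov's inequality, with probability at least $4/5$ we have $\|Y_i-\mu I\|_2^2\le\delta^2/160$ for both $i$. As $\mu\ge\delta/2$, each Hermitian matrix $Y_i$ then has at most $n/10$ eigenvalues below $\delta/4$. So $Y_1Y_2$ is bounded below by $\delta^2/16$ on a subspace of codimension at most $n/5$, which forces $\dist_{n/10}(Y_1Y_2)\ge\delta^2/20$. Therefore
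\begin{equation}\label{eq:dist-lower}
\EE\dist_{n/10}(Y_1Y_2)\ge\delta^2/25.
\end{equation}

\smallskip
\emph{Step 4: their product is nearly of low rank.}
Let $a_w=\Phi_w^{I_1}a^\circ$ and $b_w=\Phi_w^{I_2}b^\circ$. Then $0\le a_w,b_w\le1$ and
\[Y_1Y_2=\sum_{w,w'}c_wc_{w'}a_wb_{w'}.\]
Take $\cW$ from Lemma~\ref{lem:filter} with $j=100J$, and put $m=20|\cW|^2$, which is at most $(\log N)^{O(1)}$. Given $w,w'\in\cW$, choose disjoint sets $S_1,\dots,S_m\subseteq I_3$ of size $(q_0-w-w')/2$. By \eqref{eq:gamma2} we have $\EE\tr(a_w\Ad_{S_i\cup S_l}b_{w'})\le\gamma$ for $i\ne l$. So Lemma~\ref{lem:rank} gives $\EE\dist_{\lceil n/m\rceil}(a_wb_{w'})\le\sqrt{m\gamma}$. Since $|\cW|^2\lceil n/m\rceil\le n/10$,
\[\EE\dist_{n/10}(Y_1Y_2)\le25^J\sqrt{m\gamma}+\frac{2\cdot25^J}{(100J)!}\le25^J\sqrt{m\gamma}+\frac{\delta^2}{50}.\]
Comparing with \eqref{eq:dist-lower} gives $\gamma\ge\exp(-C\log^2(1/\delta))$, where $C$ does not depend on $K$. For $K$ large this contradicts the definition of $\gamma$.
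\end{proof}

\section{Simulating perturbations of high degree}\label{sec:simulate}

From now on we fix
\[r=8\lceil200\log N\rceil.\]
In this section we choose a set of words $\Omega$ and define a class of \emph{elementary} matrices on $\cH_\Omega$. These can involve monomials of any degree. Their purpose is the following lemma, which we state before giving the definitions.

\begin{lemma}\label{lem:simulate}
Let $M$ be any matrix on $\cH$ and let $E$ be a sum of at most $600N$ elementary matrices. There is $Y\in\Theta L_q$ with $\|Y\|\le e^{-N}$ and
\[|\det(M+Y)|\ge e^{-4n/N}|\det(M_\Omega+E)|.\]
\end{lemma}

Here $\Theta=\psi_1\psi_3\cdots\psi_{N-1}$ is the matrix that implements the transposition symmetry of the model (see \cite{GSV}). It is a tensor product of $2\times2$ antidiagonal matrices with non-zero entries $\pm1$. So it is real orthogonal, $\Theta^\top=\pm\Theta$, and it flips every bit. We have $\Theta\psi_i\Theta^{-1}=(-1)^{N/2-1}\psi_i^\top$ for all $i$, and hence $\Theta\Psi_S\Theta^{-1}=(-1)^{q/2}\Psi_S^\top$ for $|S|=q$. It follows that there is a sign $\eps=\eps(N,q)$ with
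\begin{equation}\label{eq:symmetry}
Y^\top=\eps Y\qquad\text{for all }Y\in\Theta L_q.
\end{equation}
Let $\Theta'$ be the tensor factor of $\Theta$ acting on $\cH'$. We use $\psi_i'$, $\Psi_S'$ and $L_w'$ for the $N-2r$ Majorana matrices of $\cH'$, their monomials and the spans of these. Thus $\psi_{2r+i}=\mathsf Z^{\otimes r}\otimes\psi_i'$.

\subsection{Prescribing individual blocks}
Write $|x|$ for the number of ones in a word $x$. Sums of words are taken in $\Z^r$. Put
\[w(x)=q-r\ \text{ if $|x|$ is even},\qquad w(x)=q-r+1\ \text{ if $|x|$ is odd}.\]

\begin{lemma}\label{lem:hankel}
Let $x,y$ be words. Let $O\in L'_{q-r}$ if $|x|+|y|$ is even, and $O\in L'_{q-r+1}$ otherwise. There is $Y\in\Theta L_q$ with $\|Y\|=\|O\|$ whose $(x,y)$ block is $\Theta'O$ and whose $(x',y')$ block vanishes unless $x'+y'=x+y$.
\end{lemma}
\begin{proof}
Let $J=\{i:x_i\ne y_i\}$. For each $i\in[r]\setminus J$ take the factor $(\psi_{2i-1}\pm\ii\psi_{2i})/2$ that changes the $i$-th bit from $y_i$ to $1-y_i$ and annihilates the other value. For $\lfloor|J|/2\rfloor$ of the indices $i\in J$ take the diagonal factor $-\ii\psi_{2i-1}\psi_{2i}$. The product of these factors is homogeneous, of degree $r$ if $|J|$ is even and $r-1$ otherwise. Multiply it by $O$, with each $\psi_i'$ replaced by $\psi_{2r+i}$, to obtain an element of $L_q$.

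The $(x'',y')$ block of this element is $\pm O$ if $x''_i=y'_i$ on $J$ and $y_i'=1-x_i''=y_i$ off $J$. All other blocks are zero. Multiplying on the left by $\Theta$ replaces $x''$ by its complement $x'$, and the condition becomes $x'+y'=x+y$. It remains to adjust the overall sign.
\end{proof}

The next fact gives a large set of words on which the unwanted blocks disappear. It is proved in Appendix~\ref{sec:appendix} by a random choice.

\begin{fact}\label{fact:code}
There are disjoint sets $\Omega,\cK\subseteq\{0,1\}^r$ with the following properties.
\begin{enumerate}
\item $\Omega$ is closed under complementing words, and $|\Omega|\ge(1-N^{-2})2^r$.
\item $|\cK|=N^6$, and $|c|$ is even for all $c\in\cK$.
\item If $c\in\cK$ and $x,x',y'\in\Omega\cup\cK$ satisfy $x'+y'=c+x$, then $\{x',y'\}=\{c,x\}$.
\end{enumerate}
\end{fact}

We fix these sets. By Lemma~\ref{lem:hankel} and \eqref{eq:symmetry}, for distinct $c\in\cK$ and $x\in\Omega\cup\cK$ and any $O\in L'_{w(x)}$, there is an element of $\Theta L_q$ of norm $\|O\|$ whose only non-zero blocks with both indices in $\Omega\cup\cK$ are
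\begin{equation}\label{eq:blocks}
\Theta'O\ \text{ at }(c,x)\qquad\text{and}\qquad\eps(\Theta'O)^\top\ \text{ at }(x,c).
\end{equation}

\subsection{Elementary matrices}
Fix $S_*\subseteq[N-2r]$ of size $q-r$ and put $\Psi_*=\Psi'_{S_*}$. A \emph{program} of size $s$ is a strictly upper triangular $s\times s$ block matrix $\cP$ each of whose blocks has the form $cI$ or $c\psi_i'\psi_j'$, with $|c|\le1$, $i\in S_*$ and $j\notin S_*$. It \emph{computes} the $(1,s)$ block of $(I-\cP)^{-1}$. This is the sum, over increasing paths from $1$ to $s$, of the product of the blocks along the path.

Every even monomial on $\cH'$ is computed by a program of size at most $N+2$, since each $\psi_i'\psi_j'$ is a product of at most two permitted blocks. Suppose that $Z_1,Z_2$ are computed by programs of sizes $s_1,s_2$. Joining these in series or in parallel shows that $Z_1Z_2$ and $c_1Z_1+c_2Z_2$, for $|c_i|\le1$, are computed by programs of size at most $s_1+s_2+2$.

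A \emph{border} is a linear map $B:\cH_\Omega\to\cH'$ with $\|B\|\le1$ whose $x$-th block lies in $\Theta'L'_{w(x)}$ for each $x\in\Omega$. A matrix on $\cH_\Omega$ is \emph{elementary} if it has the form
\begin{equation}\label{eq:elementary}
D+\eps D^\top,\qquad D=B_2^\top Z\,\Psi_*\Theta'^{-1}B_1,
\end{equation}
where $B_1,B_2$ are borders and $Z$ is computed by a program of size at most $N^4$. This class is closed under multiplication by scalars of modulus at most $1$.

\begin{proof}[Proof of Lemma~\ref{lem:simulate}]
First consider one elementary matrix \eqref{eq:elementary}, with program $\cP$ of size $s$. Put
\[\Gamma=(I_s\otimes\Theta'\Psi_*)(I-\cP),\qquad\mathbf B_1=e_s\otimes B_1,\qquad\mathbf B_2=-\eps\,e_1\otimes B_2.\]
The blocks of $\Gamma$ lie in $\Theta'L'_{q-r}$, we have $|\det\Gamma|=1$, and $\mathbf B_2^\top\Gamma^{-1}\mathbf B_1=-\eps D$. Reserve two groups of $s$ words from $\cK$. On $\Omega$ and these two groups consider the matrix
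\begin{equation}\label{eq:bordered}
\begin{pmatrix}0&\eps\mathbf B_1^\top&\eps\mathbf B_2^\top\\ \mathbf B_1&0&\Gamma\\ \mathbf B_2&\eps\Gamma^\top&0\end{pmatrix}.
\end{equation}
Its lower right $2\times2$ part has determinant of modulus one. The Schur complement of that part is
\[-\eps\,\mathbf B_2^\top\Gamma^{-1}\mathbf B_1-(\mathbf B_2^\top\Gamma^{-1}\mathbf B_1)^\top=D+\eps D^\top.\]

Do this for every summand of $E$, using fresh words each time. This takes a set $\cK'$ of at most $1200N^5\le|\cK|$ words. By \eqref{eq:blocks} there are $Y_1,Y_2\in\Theta L_q$ of norm $N^{O(1)}$ such that, restricted to $\Omega\cup\cK'$, the matrix $Y_1$ consists of the first rows and columns of all the matrices \eqref{eq:bordered} and $Y_2$ consists of their lower right parts. By Lemma~\ref{lem:hankel} with $x=y$, there is also a block diagonal $Y_3\in\Theta L_q$ whose $(x,x)$ block is $\Theta'\Psi_*$ for $x\notin\Omega\cup\cK'$ and zero otherwise.

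Let $n_2=\dim\cH_{\cK'}$ and let $n_3$ be the rank of $Y_3$, so that $n_2+n_3\le n/N^2$. Consider the polynomial
\[p(\xi,\omega)=\det(M+\xi Y_1+\xi^2Y_2+\omega Y_3).\]
Up to a factor of modulus one, its coefficient of $\omega^{n_3}$ is $\det\big((M+\xi Y_1+\xi^2Y_2)_{\Omega\cup\cK'}\big)$. In this determinant divide the rows and the columns belonging to $\cK'$ by $\xi$, and let $\xi\to\infty$. By the Schur complement computation, the coefficient of $\xi^{2n_2}\omega^{n_3}$ in $p$ has modulus $|\det(M_\Omega+E)|$. Cauchy's estimate now gives $\xi,\omega$ of modulus $e^{-2N}$ with
\[|p(\xi,\omega)|\ge e^{-2N(2n_2+n_3)}|\det(M_\Omega+E)|\ge e^{-4n/N}|\det(M_\Omega+E)|.\]
We take $Y=\xi Y_1+\xi^2Y_2+\omega Y_3$.
\end{proof}

\section{Compressing a small subspace}\label{sec:compress}

An elementary matrix only sees a subspace through its image under a border, and a border has rank at most $2^{-r}n$. Here we show that for small subspaces this costs at most half of the dimension.

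\begin{lemma}\label{lem:compress}
Let $U,V\subseteq\cH_\Omega$ be subspaces of dimension $h$, where $1\le h\le\delta_0n$. There is a border $B$ with
\[\s_{\lceil h/2\rceil}(B|_U)\ge e^{-2N}\qquad\text{and}\qquad\s_{\lceil h/2\rceil}(B|_V)\ge e^{-2N}.\]
\end{lemma}
\begin{proof}
Let $O:\cH_\Omega\to\cH'$ have $x$-th block $\sum_{|S|=w(x)}g_{x,S}\Psi_S'$, with independent standard complex Gaussian coefficients. Since $\EE\|O\|_{\HS}^2\le2^Nn$, we have $\|O\|\le e^N$ with probability at least $9/10$. We shall show that $\s_{\lceil h/2\rceil}(O|_V)\ge\eta:=e^{-N}$ with probability at least $9/10$. The same then holds for $U$, and we may take $B=e^{-N}\Theta'O$.

Apply Lemma~\ref{lem:stein} to $M=O|_V$ with $M_0=0$. The right side is at most $\eta^2n$. So with probability at least $9/10$ the sum $\sum_i\Tr(aA_ibA_i^*)$ is at most $10\eta^2n$. Fix such an outcome, and suppose for a contradiction that $\s_{\lceil h/2\rceil}(M)<\eta$.

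Let $R=OV$, and let $V'\subseteq V$ be spanned by the right singular vectors of $M$ with singular value less than $\eta$. Then $\dim R\le h$ and $\dim V'>h/2$. Writing $P_R,P_{V'}$ for the orthogonal projections, we have $a\ge1-P_R$ and $b\ge P_{V'}/2$. View $P_{V'}$ as a matrix on $\cH_\Omega$, and let $b_x$ be a diagonal block of largest trace. Then $0\le b_x\le1$, the trace $\theta=\Tr b_x$ satisfies $2^{-r-1}h\le\theta\le h$, and
\begin{equation}\label{eq:trapped}
\Tr\big((1-P_R)\Ad_Sb_x\big)\le20\eta^2n\qquad\text{for all $S$ with }|S|=w(x).
\end{equation}
Here and below $\Ad_S$, $\Phi^I_w$ and $\widehat{b_x}$ refer to $\cH'$, whose dimension is $n'=2^{-r}n$.

We have $\sum_T|\widehat{b_x}(T)|^2\le\theta/n'$ and $|\widehat{b_x}(T)|\le\theta/n'\le2^r\delta_0$. Put $t_0=\lceil(\log N)^3\rceil$. At most $2N^{t_0}$ sets $T\subseteq[N-2r]$ contain, or omit, fewer than $t_0$ elements. By \eqref{eq:scales} they contribute at most $e^{-t_0}\theta/n'$ to the sum. By Fact~\ref{fact:balanced} we may therefore choose $I\subseteq[N-2r]$ so that the sets that are not $(t_0/20)$-balanced in $I$ contribute at most $3e^{-t_0/200}\theta/n'$. Let $\cF=\sum c_w\Phi^I_w$ be the filter of Lemma~\ref{lem:filter} with $k=2$, $J=\lfloor\kappa\sqrt N/8\rfloor$ and $t=t_0/20$. Then, for a constant $c>0$,
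\begin{equation}\label{eq:flat}
\Tr(\cF b_x)=\theta\qquad\text{and}\qquad\|\cF b_x\|_{\HS}^2\le\exp(-c(\log N)^{3/2})\,\theta.
\end{equation}

For each even $w\le2J$ choose a set $S_w$ of size $w(x)-w$ disjoint from $I$. Let $P$ be the orthogonal projection onto $\sum_w\Psi'_{S_w}R$. It has rank at most $Nh\le2^{r+1}N\theta$. Applying \eqref{eq:trapped} to the sets $S\cup S_w$ with $S\subseteq I$ and $|S|=w$ gives $\Tr((1-P)\Phi^I_wb_x)\le20\eta^2n$. So by \eqref{eq:flat} and Cauchy--Schwarz,
\[\theta=\Tr(P\,\cF b_x)+\Tr((1-P)\cF b_x)\le\big(2^{r+1}Ne^{-c(\log N)^{3/2}}\big)^{1/2}\theta+5^J\cdot20\eta^2n.\]
As $2^r=N^{O(1)}$ and $\theta\ge2^{-r-1}$, each term on the right is at most $\theta/3$. This is a contradiction.
\end{proof}

\section{A step of the repair}\label{sec:step}

The \emph{parity} of a standard basis vector of $\cH$, $\cH_\Omega$ or $\cH'$ is $(-1)^l$, where $l$ is its total number of ones. Each of these spaces splits into two \emph{sectors} of equal, even dimension according to parity. Put $\chi=(-1)^{N/2}$, and call a linear map between these spaces \emph{graded} if it multiplies parity by $\chi$.

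Since $q$ and $r$ are even, $\Theta$, $\Theta'$, all elements of $\Theta L_q$ and all borders are graded. Programs compute operators that preserve parity, so elementary matrices are graded too. The main lemma of this section says that one elementary matrix removes a constant fraction of the small singular values.

\begin{lemma}\label{lem:step}
Let $|z|\ge1/N$ and $0<\eta\le|z|/2$. Let $M=R-z\Theta_\Omega$, where $R$ is a graded matrix on $\cH_\Omega$ with $R^\top=\eps R$. Suppose that $\|M\|\le e^N$ and $\nu(M,\eta)\le\delta_0n$. If $\eta\le1$, there is an elementary matrix $E$ with $\|E\|\le\eta/4$ and
\[\nu(M+E,e^{-11N}\eta)\le(1-1/1536)\,\nu(M,\eta).\]
\end{lemma}

We begin with a lemma from linear algebra. Let $V$ and $U$ be the spans of the right singular vectors of $M$ and of $M^\top$, respectively, with singular value less than $\eta$. We write $E|_{U\times V}$ for the matrix of the bilinear form $(u,v)\mapsto u^\top Ev$ in orthonormal bases of $U$ and $V$.

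\begin{lemma}\label{lem:increment}
Let $M$ be any square matrix. Suppose that $\|E\|\le1$ and $\s_j(E|_{U\times V})\ge\gamma>0$. Then for one of the two values $\xi=\pm\eta\gamma/4$ we have
\[\nu(M+\xi E,\eta\gamma^2/20)\le\nu(M,\eta)-\lceil j/2\rceil.\]
\end{lemma}
\begin{proof}
In singular bases, $M=\Sigma\oplus\Sigma'$ with $\Sigma\ge\eta>\Sigma'$, and $E$ has blocks $E_{il}$ with $\s_j(E_{22})\ge\gamma$. As $\gamma\le1$, we have $\|(\Sigma+\xi E_{11})^{-1}\|\le2/\eta$. The Schur complement of this block in $M+\xi E$ is
\[S(\xi)=\Sigma'+\xi E_{22}-\xi^2E_{21}(\Sigma+\xi E_{11})^{-1}E_{12},\]
and the last term has norm at most $|\xi|\gamma/2$. Hence $\s_j(S(\xi)-S(-\xi))\ge|\xi|\gamma$. By Weyl's inequality, $\s_{\lceil j/2\rceil}(S(\xi))\ge\eta\gamma^2/8$ for one choice of sign.

Now $M+\xi E$ is obtained from $(\Sigma+\xi E_{11})\oplus S(\xi)$ by multiplying on each side by a block unitriangular matrix whose off-diagonal block has norm at most $1/2$. The inverses of these matrices have norm at most $3/2$. The lemma follows, since $\frac49\cdot\frac18>\frac1{20}$.
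\end{proof}

We also need an operator that is computed by a short program and behaves like a random unitary. We use two standard facts about the Clifford group on $p$ qubits. First, it is a unitary $2$-design: for $l\le2$, a polynomial that is homogeneous of degree $l$ in the entries and of degree $l$ in their conjugates has the same mean for a uniformly random Clifford unitary as for a Haar unitary \cite{DCEL}. Second, up to a phase each Clifford unitary is a product of $O(p^2)$ Hadamard, phase and controlled-NOT gates \cite{AG}. Up to a phase, each such gate is a product of a bounded number of operators $(1\pm\ii\mathsf P)/\sqrt2$, where $\mathsf P$ is a tensor product of Pauli matrices.

\begin{fact}\label{fact:design}
Fix a sector of $\cH'$. There is a random operator $Z$ on $\cH'$, always computed by a program of size at most $N^4$, that is a unitary $2$-design on this sector and vanishes on the other.
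\end{fact}
\begin{proof}
Identify the sector with a system of qubits by forgetting the last bit. The operators $\mathsf X_j\mathsf X_{\mathrm{last}}$ and $\mathsf Z_j$ are even monomials up to phase, and they act on the sector as $\mathsf X_j$ and $\mathsf Z_j$. So every $\mathsf P$ is the restriction of an even monomial, up to phase. The projection onto the sector is $(1\pm\mathsf Z\otimes\cdots\otimes\mathsf Z)/2$. Thus $Z$ can be taken to be a product of $O(N^2)$ factors, each computed by a program of size $O(N)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
We may assume that $\nu=\nu(M,\eta)\ge1$. By Lemma~\ref{lem:increment}, it is enough to find an elementary $E$ with $\|E\|\le1$ and
\begin{equation}\label{eq:step-goal}
\s_j(E|_{U\times V})\ge e^{-5N}\qquad\text{for some }j\ge\nu/768.
\end{equation}
As $M$ is graded, $U$ and $V$ are the sums of their intersections $U_\pm$ and $V_\pm$ with the sectors. The block of $M$ from parity $e$ to parity $\chi e$ is square, so $\dim V_e=\dim U_{\chi e}$. Fix $e$ for which this dimension, $h$, is at least $\nu/2$.

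\smallskip
\emph{The case $h\ge3$.}
Put $k=\lceil h/2\rceil\ge2$. Lemma~\ref{lem:compress} gives a border $B$ that is bounded below by $e^{-2N}$ on $k$-dimensional subspaces $U'\subseteq U_{\chi e}$ and $V'\subseteq V_e$. Let $\mathbf u,\mathbf v$ be matrices whose columns are orthonormal bases of $BU'$ and $BV'$. These have parities $e$ and $\chi e$. Take $Z$ from Fact~\ref{fact:design} for the sector of parity $e$, and put
\[\widetilde Z=Z\Psi_*\Theta'^{-1}\qquad\text{and}\qquad\Lambda=\mathbf u^\top\widetilde Z\mathbf v+\eps(\mathbf v^\top\widetilde Z\mathbf u)^\top.\]
For the moments below we may treat $\widetilde Z$ as a Haar unitary from the sector of parity $\chi e$ to the sector of parity $e$, extended by zero. If these sectors have dimension $\ell$, the standard formulas for Haar moments give
\[\EE\|\mathbf u^\top\widetilde Z\mathbf v\|_{\HS}^2=\frac{k^2}\ell,\qquad\EE\sum_i\s_i(\mathbf u^\top\widetilde Z\mathbf v)^4=\frac{2k^3\ell-k^4-k^2}{\ell(\ell^2-1)}\le\frac{3k^3}{\ell^2}.\]
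If $\chi=-1$ then the second term of $\Lambda$ vanishes. If $\chi=1$ it satisfies the same two formulas, and
\[\EE\|\Lambda\|_{\HS}^2=\frac{2k^2+2\eps\|\mathbf u^*\mathbf v\|_{\HS}^2}\ell\ge\frac{2k^2-2k}\ell\ge\frac{k^2}\ell.\]
In both cases a uniformly chosen singular value $\s$ of $\Lambda$ satisfies $\EE\s^2\ge k/\ell$ and $\EE\s^4\le48k^2/\ell^2$. By the Paley--Zygmund inequality, $\PP(\s^2\ge k/(2\ell))\ge1/192$. So for some outcome of $Z$, at least $k/192\ge\nu/768$ singular values of $\Lambda$ are at least $n^{-1/2}$. Since $e^{-4N}/(2\sqrt n)\ge e^{-5N}$, the elementary matrix $E=\frac12B^\top(\widetilde Z+\eps\widetilde Z^\top)B$ satisfies \eqref{eq:step-goal}.

\smallskip
\emph{The case $h\le2$.}
Now $\nu\le4$, so it suffices to achieve $j=1$. We first find unit vectors $u\in U_{\chi e}$ and $v\in V_e$ for which the graded matrix $\Upsilon=vu^\top+\eps uv^\top$ satisfies
\begin{equation}\label{eq:upsilon}
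\|\Upsilon\|_{\HS}\ge e^{-2N}.
\end{equation}
We have $\|\Upsilon\|_{\HS}^2=2+2\eps|u^*v|^2$. So any choice works if $\eps=1$, and if $\chi=-1$ or $h=2$ we can take $u\perp v$.

There remains the case $\eps=-1$, $\chi=1$, $h=1$. If $\Theta$ were antisymmetric, then the block of $M$ on our sector would be antisymmetric of even order. Its singular values would come in equal pairs, contradicting $h=1$. So $\Theta$ is symmetric and $M+M^\top=-2z\Theta_\Omega$. The matrix $\Theta_\Omega$ is orthogonal because $\Omega$ is closed under complements. Hence
\[2|z|\le\|Mv\|+\|M^\top v\|\le2\eta+e^N\|v-(u^*v)u\|.\]
Thus $\|v-(u^*v)u\|\ge|z|e^{-N}\ge e^{-2N}$, which gives \eqref{eq:upsilon}.

The graded matrices on $\cH_\Omega$ have an orthogonal basis consisting of the matrices $D$ with a single non-zero block $\Theta'\Psi'_T$, in a position $(x,y)$ with $|T|\equiv|x|+|y|\pmod2$. There are at most $n^2$ of these and each has $\|D\|_{\HS}\ge1$. As $\Upsilon^*$ is graded, one of them satisfies
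\[|u^\top(D+\eps D^\top)v|=|\Tr(D\Upsilon)|\ge e^{-2N}/n.\]
Finally, $E=\frac12(D+\eps D^\top)$ is elementary. Indeed, take monomials $\Psi_{(1)},\Psi_{(2)}$ on $\cH'$ of degrees $w(y),w(x)$. Let $B_1$ have the single block $\frac12\Theta'\Psi_{(1)}$ at $y$, and let $B_2$ have the single block $\Theta'\Psi_{(2)}$ at $x$. Monomials and $\Theta'$ commute up to sign and equal their transposes up to sign. So as $Z$ runs over the even monomials, \eqref{eq:elementary} produces $\frac12\Theta'\Psi_T'$ in position $(x,y)$ for every $T$ of the right parity, up to a phase that we absorb into $B_1$. This $E$ satisfies \eqref{eq:step-goal}.
\end{proof}

\section{Iterating the repair}\label{sec:iterate}

We can now prove the deterministic statement \eqref{eq:sketch-repair}.

\begin{prop}\label{prop:repair}
Let $W\in L_q$, $|z|\ge1/N$ and $M=W-z$. Suppose that $\|M\|\le e^N/2$ and $\nu(M_\Omega,\eta_0)\le\delta_0n$. Then there is $Y\in L_q$ with $\|Y\|\le e^{-N}$ and
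\[n^{-1}\log|\det(M+Y)|\ge F_{\eta_0}(M)-7/N.\]
\end{prop}
\begin{proof}
Let $M_1=(\Theta M)_\Omega=\Theta_\Omega M_\Omega$. It has the same singular values as $M_\Omega$, and by \eqref{eq:symmetry} it has the form required in Lemma~\ref{lem:step}. This form is preserved when we add an elementary matrix. Apply Lemma~\ref{lem:step} $600N$ times, starting from the threshold $\eta_0/n$ and multiplying the threshold by $e^{-11N}$ each time. The norms of the resulting elementary matrices sum to at most $\eta_0/n$, so the hypotheses hold throughout. Let $E$ be their sum. Since $n(1-1/1536)^{600N}<1$, every singular value of $M_1+E$ is at least $e^{-7000N^2}$.

If $\s_j(M_1)\ge\eta_0$ then $\s_j(M_1+E)\ge(1-1/n)\s_j(M_1)$, and there are at most $\delta_0n$ other indices $j$. Hence
\[\log|\det(M_1+E)|\ge\sum_j\log\max\{\s_j(M_\Omega),\eta_0\}-2-7000N^2\delta_0n.\]
Put $l=n-\dim\cH_\Omega\le n/N^2$. By interlacing, $\s_j(M_\Omega)\ge\s_{j+2l}(M)$ for $j\le n-2l$. So the sum above is at least
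\[nF_{\eta_0}(M)-2lN-l\log(1/\eta_0).\]
Together these give $\log|\det(M_1+E)|\ge nF_{\eta_0}(M)-3n/N$. Now apply Lemma~\ref{lem:simulate} to $\Theta M$ and $E$, and multiply the resulting matrix by $\Theta^{-1}$.
\end{proof}

\section{Completing the proof}\label{sec:completion}

We need two more lemmas. The first shows that adding a small multiple of $G$ is, on average, almost as good as adding the best tiny element of $L_q$.

\begin{lemma}\label{lem:transfer}
Let $M$ be a fixed $n\times n$ matrix, let $Y\in L_q$ and let $t>0$. Then
\[\frac1n\EE\log|\det(M+tG)|\ge\max\Big\{\frac1n\log|\det(M+Y)|-\frac{2\sqrt d\,\|Y\|_2}t,\ \log\frac t{2\sqrt d}\Big\}.\]
\end{lemma}
\begin{proof}
Put $s=t/\sqrt d$. For any $Y_0\in L_q$ with $\|Y_0\|_2=1$ we can write $tG=sgY_0+G^\perp$. Here $g$ is a standard complex Gaussian, and $G^\perp$ is independent of $g$ and has the same law as $e^{\ii\theta}G^\perp$ for all real $\theta$. The function $\xi\mapsto\log|\det(M+sgY_0+\xi G^\perp)|$ is subharmonic, so
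\[\EE\log|\det(M+tG)|\ge\EE\log|p(sg)|,\qquad\text{where }p(\xi)=\det(M+\xi Y_0).\]
By Jensen's formula and $\EE\log|g|>-\log2$, for all $\zeta\in\C$ and $y\ge0$,
\[\EE\log|sg-\zeta|\ge\log\max\{|\zeta|,s/2\}\ge\log|y-\zeta|-2y/s.\]
We sum these inequalities over the at most $n$ roots of $p$. The first bound follows on choosing $Y_0$ with $Y=\|Y\|_2Y_0$ and $y=\|Y\|_2$ (it is trivial if $p\equiv0$). The second follows on choosing $Y_0$ to be a monomial, as then $p$ has degree $n$ and leading coefficient of modulus one.
\end{proof}

The second is a routine consequence of Theorem~\ref{thm:PS}, proved in Appendix~\ref{sec:appendix}. Put $f_\eta(z)=\tau(\log\max\{|\mathsf x-z|,\eta\})$, which decreases to $f(z)$ as $\eta\downarrow0$.

\begin{lemma}\label{lem:bulk}
For fixed $z\in\C$ and $\eta\in(0,1)$ we have $\EE|F_\eta(X-z)-f_\eta(z)|\to0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
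Fix $z\ne0$ with $f(z)>-\infty$. As $f$ is locally integrable, this excludes a set of measure zero. Put $t=1/N$ and realize $X$ as $W+tG'$, where $W=\sqrt\rho\,H+\sqrt{1-\rho-t^2}\,G$ and $G'$ is an independent copy of $G$. Let $M=W-z$.

Let $\mathcal E$ be the event that $M$ satisfies the hypotheses of Proposition~\ref{prop:repair}. Lemma~\ref{lem:wegner} with $\delta=\delta_0^2$ gives $\EE\,\nu(M_\Omega,\eta_0)\le\delta_0^2n$, and we have $\EE\|W\|^2\le n$. So $\PP(\mathcal E^c)\le2\delta_0$. We apply Lemma~\ref{lem:transfer} conditionally on $W$, using on $\mathcal E$ the matrix $Y$ from Proposition~\ref{prop:repair}. Since $d\le2^N$, this gives
\[\EE[f_N(z)\mid W]\ge\begin{cases}F_{\eta_0}(M)-8/N&\text{on }\mathcal E,\\-N&\text{on }\mathcal E^c.\end{cases}\]
As $F_{\eta_0}(M)\le\|M\|_2$ and $\EE\|M\|_2^2$ is bounded, we conclude that
\begin{equation}\label{eq:final1}
\EE f_N(z)\ge\EE F_{\eta_0}(M)-o(1).
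\end{equation}

Now fix a small $\eta>0$. By Lemma~\ref{lem:wegner} with $r=0$,
\begin{equation}\label{eq:final2}
\EE F_\eta(M)-\EE F_{\eta_0}(M)=\int_{\eta_0}^\eta\frac{\EE\,\nu(M,s)}{ns}\,ds\le\int_0^\eta\exp\Big(-\sqrt{K^{-1}\log(1/s)}\Big)\frac{ds}s,
\end{equation}
and the right side tends to $0$ with $\eta$. By the Hoffman--Wielandt inequality, $|F_\eta(M)-F_\eta(X-z)|\le t\|G'\|_2/\eta$. So Lemma~\ref{lem:bulk} gives $\EE F_\eta(M)\to f_\eta(z)\ge f(z)$. Combining this with \eqref{eq:final1} and \eqref{eq:final2} and letting $\eta\to0$, we get
\[\liminf_{N\to\infty}\EE f_N(z)\ge f(z).\]
In the other direction, $f_N(z)\le F_\eta(X-z)$ for every $\eta$, so $\EE(f_N(z)-f(z))_+\to0$ by Lemma~\ref{lem:bulk}. Hence $\EE|f_N(z)-f(z)|\to0$ for almost every $z$.

The eigenvalues of $X$ satisfy $n^{-1}\sum|\zeta_j|^2\le\|X\|_2^2$. So for a compact set $\mathcal D\subseteq\C$,
\[\EE\int_{\mathcal D}f_N(z)^2\,d^2z\le\EE\,\frac1n\sum_j\int_{\mathcal D}\log^2|z-\zeta_j|\,d^2z=O_{\mathcal D}(1).\]
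By uniform integrability, $\EE\int_{\mathcal D}|f_N-f|\,d^2z\to0$. For every smooth compactly supported $\phi$ we therefore have
\[\int\phi\,d\mu_X=\frac1{2\pi}\int f_N\,\Delta\phi\,d^2z\longrightarrow\frac1{2\pi}\int f\,\Delta\phi\,d^2z=\int\phi\,d\mu_{\mathsf x}\]
in probability. Since $\mu_{\mathsf x}$ is a probability measure, the theorem follows.
\end{proof}

\appendix
\section{Deferred proofs}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:stein}]
Let $\phi_i=\Tr(A_i^*Mb)$, which is bounded and has bounded derivatives. For the holomorphic derivative $\partial_i$ in $g_i$ we have $\partial_iM=A_i$ and $\partial_ib=-\eta^{-2}bM^*A_ib$. Since $1-\eta^{-2}MbM^*=a$, this gives $\partial_i\phi_i=\Tr(A_i^*aA_ib)$. Now sum the identities $\EE\,\partial_i\phi_i=\EE\,\overline{g_i}\phi_i$ over $i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:filter}]
Let $\theta=kt/N\le1/2$, let $\cT_J$ be the Chebyshev polynomial of degree $J$, and put
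\[p(y)=\frac{\cT_J(y/(1-\theta))}{\cT_J(1/(1-\theta))},\qquad\cF=p\big((\Phi_1^I)^k\big).\]
Then $p(1)=1$ and $|p|\le1$ on $[0,1]$. On $[0,1-\theta]$ we have $|p|\le2(1+\sqrt{2\theta})^{-J}\le2e^{-J\sqrt\theta/2}$. By \eqref{eq:Ad}, the eigenvalue of $(\Phi_1^I)^k$ on $\Psi_T$ is $(1-2|T\cap I|/|I|)^k\in[0,1]$. If $T$ is $t$-balanced this is at most $e^{-20\theta}\le1-\theta$. This proves (1).

The moduli of the coefficients of $p$ sum to at most $|\cT_J(2\ii)|\le5^J$. For $l\le kJ$ we have $(\Phi_1^I)^l=\EE\,\Phi_w^I$, where $w$ is the number of elements that occur an odd number of times in $l$ independent uniform draws from $I$. If $w\le l-2j$ then at least $j$ draws repeat an earlier value. As $l^2\le|I|$, this has probability at most $\binom lj(l/|I|)^j\le1/j!$. So (2) holds with $\cW$ the set of non-negative numbers $ik-2i'$ with $0\le i\le J$ and $0\le i'<j$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:code}]
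Put $r'=r/8\ge200\log N$. Choose $N^6$ words $c_i$ independently and uniformly among the words with an even number of ones that are supported on the first $r'$ coordinates. The first $r'-1$ coordinates of each are independent fair bits. So two given words differ in fewer than $r'/4$ places with probability at most $e^{-r'/10}$, and a given non-trivial relation $c_i+c_j=c_k+c_l$ holds with probability at most $2^{1-r'}$. By a union bound we can fix an outcome in which none of these events occurs. Let $\cK$ be the resulting set.

Call a word $x$ \emph{bad} if $|x|\notin(0.4r,0.6r)$, or if there are distinct $c,c'\in\cK$ such that $x$ agrees with $c'$ wherever $c$ and $c'$ differ. The proportion of bad words is at most $2e^{-r/50}+N^{12}2^{-r'/4}\le N^{-2}/2$. Let $\Omega$ consist of the words $x$ such that neither $x$ nor its complement is bad. Then (1) and (2) hold, and $\Omega\cap\cK=\emptyset$ because words of $\cK$ have at most $r/8$ ones.

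Suppose that $x'+y'=c+x$ as in (3). If $x\in\cK$ then $|x'|+|y'|\le r/4$. So $x',y'\in\cK$, and the relation is trivial. If $x\in\Omega$ then $0.4r<|x'|+|y'|<0.8r$. So exactly one of $x',y'$, say $c'$, lies in $\cK$. Since $c+x-c'\in\{0,1\}^r$, the word $x$ agrees with $c'$ wherever $c$ and $c'$ differ. As $x$ is not bad, $c'=c$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bulk}]
Consider a product of $k$ factors, each equal to $H_1$ or $H_2$. The derivative of its normalized trace in the coupling $g_S$ of $H_i$ is $d^{-1/2}\widehat{Y_i}(S)$, where $Y_i$ is a sum of at most $k$ products of length $k-1$. By Theorem~\ref{thm:PS}, $\EE\|Y_i\|_2^2$ is bounded. So by the Poincar\'e and Bessel inequalities the normalized trace has variance $O_k(1/d)$.

Hence all moments of $(X-z)^*(X-z)$ converge in probability to those of the bounded operator $|\mathsf x-z|^2$. The empirical distribution of the singular values of $X-z$ therefore converges weakly in probability to the distribution of $|\mathsf x-z|$. Its second moment has bounded expectation, while $\log\max\{s,\eta\}$ is continuous and grows logarithmically. The lemma follows.
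\end{proof}

\end{document}
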